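\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newcommand{\ri}{\mathcal{R}}
\newcommand{\cech}{\mathcal{C}}
\newcommand{\balls}{\mathcal{B}}
\newcommand{\parts}{\mathcal{P}}
\newcommand{\man}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hyp}{\mathbb{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Geo}{Geo}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{Linear-Sized Topological Approximations\\Using Random Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

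\begin{abstract}
The Rips filtration of an arbitrary metric space on $n$ points is known to
have a $\mathrm{polylog}(n)$-approximation of polynomial size. We construct an
$O(\sqrt{\log n})$-approximation with only $O(n)$ simplices, counted over all
dimensions and all scales. In doubling dimension $\Delta$ the factor is
$O(\sqrt\Delta)$, and the constant in the size bound is still absolute.
Both factors are optimal for linear size.

We also show that constant factors cost quasi-polynomial size. Every metric
space has a $\sqrt2$-approximation of size $n^{O(\log n\log\log n)}$, whereas
smaller factors are known to require exponential size. No constant factor can
be achieved by simplicial complexes of polynomial size, and approximations of
polynomial size that respect homotopy types need a factor of
$(\log n)^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

\subparagraph*{Motivation and previous work}
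Persistent homology describes a finite metric space by the homology classes
that are born and die in its Rips complexes as the scale grows. On $n$ points,
these complexes eventually have $2^n-1$ simplices, of which about $n^{k+1}$ lie
in the $k$-skeleton. It is therefore common to replace them by a
\emph{$c$-approximation}: a smaller filtration whose barcode is correct up to a
factor of $c$ in the scale. We study how small such an approximation can be.

For spaces of doubling dimension $\Delta$, Sheehy~\cite{sheehy} found
$(1+\eps)$-approximations with $k$-skeleta of size $n(1/\eps)^{O(k\Delta)}$.
A general metric space can have $\Delta=\Theta(\log n)$, and then nothing is
gained. Choudhary, Kerber and Raghvendra~\cite{ckr} showed that a coarser
factor helps. For points in $\R^d$, they used the permutahedral tessellation to
get a $6(d+1)$-approximation whose $k$-skeleton has size $n2^{O(d\log k)}$ per
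scale. Through embeddings and dimension reduction, they deduced an
$O(\log^{5/2}n/\sqrt{\log\log n})$-approximation of size $n^{O(1)}$ per scale
for all metric spaces. The same authors later obtained the factor $2d^{1/4}$
with $n2^{O(d\log k+d)}$ simplices or $n2^{O(d)}$ cubical
cells~\cite{ckr-cubical}. With polynomially many cubical cells, this gives the
factor $O(\log^{1/4}n)$ for Euclidean inputs. For general metrics it gives
$O(\log^{3/4}n)$, if their scale balancing is also applied to the distortion of
Bourgain's embedding. We know of no better bounds.

In the other direction, McCabe~\cite{mccabe} recently proved that each fixed
$c<\sqrt2$ requires exponential size, and that each fixed $c$ requires
superlinear size. For constant $c\ge\sqrt2$, this leaves the whole range from
slightly superlinear to exponential size open.

\subparagraph*{Our contributions}
Unless a skeleton is specified, size means the number of simplices of all
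dimensions over all scales. None of our bounds depends on the spread of the
input.

\textbf{Upper bounds}:
Our main result is that every $n$-point metric space of doubling dimension
$\Delta$ has a $113\sqrt\Delta$-approximation with at most $75n$ simplices
(Theorem~\ref{thm:main}). It is a nested filtration on the input points, it
approximates homotopy types as well as homology, and it can be found in
expected polynomial time. The factor is $O(\sqrt{\log n})$ for all metric
spaces, and $O(\sqrt d)$ for points in $\R^d$ under any norm. For general
metrics, this improves both the factor and the size in \cite{ckr} and
\cite{ckr-cubical}. In $\R^d$, it improves the factor of~\cite{ckr} and removes
all dependence of the size on $d$ and $k$. For any $c\ge17$, the same scheme
gives a $c$-approximation with $k$-skeleton of size
$O(n)\,2^{O(k\Delta/c^2)}$ (Theorems~\ref{thm:ratio} and~\ref{thm:size}).

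Our second result is that exponential size is needed only below $\sqrt2$:
every metric space has a $\sqrt2$-approximation of size
$n^{O(\log n\log\log n)}$ (Theorem~\ref{thm:quasi}). For Euclidean inputs, a
short argument gives the factor $2^{1/4}+\eps$ with polynomial size
(Theorem~\ref{thm:euclid}). These two statements concern barcodes only, and we
do not claim a polynomial running time for them.

\textbf{Lower bounds}:
Some spaces need size $\Omega(n)\,2^{\Omega(\Delta/c^2)}$ already in the
$1$-skeleton (Theorem~\ref{thm:girth}), so the main result is optimal up to
constants. This is McCabe's girth argument with the parameters made explicit.
Two further bounds need other constructions. For every fixed $c$ and
coefficients in $\mathbb F_2$, some spaces need $n^{(\ln n)^{1/(3c^2)}}$
simplices (Theorem~\ref{thm:proj}). If the approximation must respect homotopy
types, some spaces need $n^{\Omega(\log\log n/\log 2c)}$ simplices, uniformly
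for $c\le\ln n$ (Theorem~\ref{thm:hyp}). In that setting, a polylogarithmic
factor is unavoidable for polynomial size.

\textbf{Methods}:
Like~\cite{ckr}, we group points into cells and record which cells are close.
In place of an embedding and a lattice, we partition the metric space itself by
random balls, following Bartal~\cite{bartal}; see~\cite{gkl} for doubling
spaces. The number of cells that meet a small set has a geometric tail, a
phenomenon used for spanners by Miller, Peng, Vladu and Xu~\cite{mpvx}. We
observe that the tail stays geometric throughout a hierarchy of partitions, and
that it pays for \emph{all} faces of the simplex spanned by these cells. The
square root in the factor comes from the scale balancing
of~\cite{ckr-cubical}.

The $\sqrt2$-approximation rests on entropy regularization. That idea is due to
Frick, Hosseini, Myzelev, Narnapatti and Vasileuski~\cite{frick}, who combine
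it with Morse theory to factor Postnikov maps of $n$-vertex complexes through
complexes of dimension $O(\log^2n)$. We need to bound the number of simplices,
and do so by a sampling argument in place of Morse theory.
Theorem~\ref{thm:proj} uses a multi-level version of the block pattern behind
the small triangulations of projective space by Adiprasito, Avvakumov and
Karasev~\cite{aak}. Theorem~\ref{thm:hyp} uses barycentric
straightening~\cite{bcg,ls}.

\subparagraph*{Outline of the paper}
Section~\ref{sec:back} fixes the terminology, and Section~\ref{sec:part}
develops the random partitions. Section~\ref{sec:scheme} proves the main
result. Section~\ref{sec:const} treats constant factors,
Section~\ref{sec:lower} contains the lower bounds, and
Section~\ref{sec:concl} lists what remains open.

\section{Topological background}
\label{sec:back}

We refer to~\cite{eh,hatcher} for the standard facts used below.

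\subparagraph*{Simplicial complexes}
Let $P$ be a metric space with $n\ge2$ points. The \emph{Rips complex}
$\ri_\alpha=\ri_\alpha(P)$ consists of the non-empty subsets of diameter at
most $\alpha$. (Using $2\alpha$, as in~\cite{ckr}, changes no approximation
factor.) For $P\subset\R^d$, the \emph{\v Cech complex} $\cech_\alpha$ is the
nerve of the closed $\alpha$-balls around $P$, and
$\cech_{\alpha/2}\subseteq\ri_\alpha\subseteq\cech_{\alpha/\sqrt2}$.
We view the realization $|K|$ of a complex $K$ as the set of probability
measures supported on a simplex of $K$. Simplicial maps $f,g:K\to L$ are
\emph{contiguous} if $f(\sigma)\cup g(\sigma)\in L$ for all $\sigma\in K$.
Contiguous maps are homotopic.

\subparagraph*{Filtrations and approximations}
A \emph{filtration} is a nested family $(X_\alpha)_{\alpha>0}$ of finite
simplicial complexes, and its \emph{size} is the number of simplices in their
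union. Homology is taken over a fixed field. We call $X$ a
\emph{$c$-approximation} of a filtration $K$ if, in every degree, there are maps
$H(K_\alpha)\to H(X_{c\alpha})$ and $H(X_\alpha)\to H(K_{c\alpha})$ that are
natural in $\alpha$ and whose two composites are induced by inclusion. By
default, $K$ is the Rips filtration.

We call $X$ a \emph{homotopy $c$-approximation} if the same holds for continuous
maps, after replacing $X$ and $K$ by diagrams of spaces joined to them by
zigzags of natural homotopy equivalences~\cite{bl,mccabe}. It is then a
$c$-approximation over every field. A sufficient condition is that there is a
filtration $Y$ with $K_{\alpha/c}\subseteq Y_\alpha\subseteq K_{c\alpha}$ such
that $X_\alpha\subseteq Y_\alpha$ is a homotopy equivalence for all $\alpha$.
The following necessary condition is immediate from the definitions.

\begin{lemma}\label{lem:factor}
If $X$ is a $c$-approximation, then $H(\ri_\alpha)\to H(\ri_{c^2\alpha})$
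factors through $H(X_{c\alpha})$. If $X$ is a homotopy $c$-approximation, then
$|\ri_\alpha|\hookrightarrow|\ri_{c^2\alpha}|$ factors through $|X_{c\alpha}|$
up to homotopy.
\end{lemma}

On the level of homology, only the long bars matter.

\begin{lemma}\label{lem:realize}
Suppose that a Rips or \v Cech filtration on $n$ points has at most $N$ bars
$[a,b)$ of positive degree with $b>c^2a$, all of degree at most $D$. Then it
has a $c$-approximation of size at most $2n+2^{D+2}N$.
\end{lemma}
\begin{proof}
The other bars of positive degree form a direct summand on which the maps from
$\alpha$ to $c^2\alpha$ vanish, so deleting them gives a $c$-interleaved module.
To realize it, take a minimum spanning tree, with each edge entering at its
original scale. This accounts for degree $0$. For each long bar $[a,b)$ of
degree $k\ge1$, attach the boundary of a new $(k+1)$-simplex at one vertex at
scale $a$, and fill it at scale $b$.
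\end{proof}

\section{Nets and random partitions}
\label{sec:part}

The \emph{doubling dimension} of $P$ is the least $\Delta\ge1$ such that every
$C\subseteq P$ is a union of at most $2^\Delta$ sets of diameter at most
$\diam(C)/2$. It is at most $\log_2n$, and it is $O(d)$ for subsets of a
$d$-dimensional normed space. In what follows, $\Delta$ can be any upper bound
for it. We fix a parameter $t\ge1$ and rescale $P$ so that all non-zero
distances exceed $64t$.

\subparagraph*{Nets}
Let $N_0=P$, and let $N_j$ be a maximal subset of $N_{j-1}$ with pairwise
distances greater than $2^{j-1}$. Every point of $P$ is at distance less than
$2^j$ from $N_j$. Let $\balls_j$ be the family of closed balls in $P$ of radius
$2^{j+1}$, one around each point of $N_j$. The triangle inequality gives:
\begin{itemize}
\item[(B1)] every set of diameter at most $2^j$ lies in a member of $\balls_j$;
\item[(B2)] every member of $\balls_j$ lies in a member of $\balls_{j+1}$.
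\end{itemize}
The \emph{weight} of $A\in\balls_j$ is $w_j(A)=\diam(A)/2^{j+2}\in[0,1]$. The
total weight is linear, whatever the dimension and the spread.

\begin{lemma}\label{lem:weight}
$\sum_{j\ge0}\sum_{A\in\balls_j}w_j(A)\le16n$.
\end{lemma}
\begin{proof}
Call $(x,i)$ \emph{crowded} if $x\in N_i$ and another point of $N_i$ lies
within $3\cdot2^i$ of $x$. Points of $N_{i+4}$ are more than $8\cdot2^i$ apart.
So if $(x,i)$ is crowded and $x\in N_{i+4}$, the nearby point lies in
$N_i\setminus N_{i+4}$, and it serves no other such $x$. Hence there are at most
$\sum_i2|N_i\setminus N_{i+4}|\le8n$ crowded pairs.

Let $A\in\balls_j$ have center $x$ and positive weight. Take $y\in A$ farthest
from $x$, and define $0\le i\le j$ by $2^i<\dist(x,y)\le2^{i+1}$. Then
$w_j(A)\le2^{i-j}$. A point of $N_i$ closest to $y$ differs from $x$ and lies
within $3\cdot2^i$ of it, so $(x,i)$ is crowded. Charge $w_j(A)$ to this pair.
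Each pair receives at most $\sum_{j\ge i}2^{i-j}=2$.
\end{proof}

\subparagraph*{Partitions on one scale}
For $s\ge0$, let $\Geo(s)$ be the number of independent trials, each with
success probability $e^{-s}$, up to and including the first success. We write
$M\preceq\Geo(s)$ for stochastic domination.

\begin{lemma}\label{lem:split}
Let $C\subseteq P$ have diameter at most $2D$. There is a random partition of
$C$ into parts of diameter at most $D$ with the following property. For every
non-empty $A\subseteq C$ of diameter at most $\delta\le D/8$, the number $M$ of
parts meeting $A$ satisfies $M\preceq\Geo(24\Delta\delta/D)$.
\end{lemma}
\begin{proof}
If $\diam C\le D$, use a single part. Otherwise let $W\subseteq C$ be maximal
with pairwise distances greater than $D/8$. Then $|W|\le16^\Delta$, so
$\lambda:=4\ln(|W|+1)/D\le12\Delta/D$. Draw independent closed balls, with
center uniform in $W$ and with an independent radius $\rho\in[D/4,D/2]$ of
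density proportional to $e^{-\lambda\rho}$. Assign each point of $C$ to the
first ball containing it. All points are assigned once every center has been
drawn.

Put $G(u)=\Pr[\rho\ge u]$. This function is $1$ for $u\le D/4$ and $0$ for
$u\ge D/2$. In between,
\[
G(u)=\frac{(|W|+1)e^{-\lambda(u-D/4)}-1}{|W|},\qquad
-G'(u)=\lambda\Bigl(G(u)+\frac1{|W|}\Bigr).
\]
Let $\Phi(u)=\sum_{x\in W}G(\dist(x,A)+u)$. Some $x\in W$ has
$\dist(x,A)\le D/8$, so $\Phi\ge1$ on $[0,D/8]$. On this interval, apart from
finitely many points, $-\Phi'\le\lambda(\Phi+1)\le2\lambda\Phi$. Hence
$\Phi(\delta)\ge e^{-2\lambda\delta}\Phi(0)$.

A random ball meets $A$ with probability $\Phi(0)/|W|$, and it contains $A$ with
probability at least $\Phi(\delta)/|W|$. So the balls that meet $A$ contain it
independently, each with probability at least $e^{-2\lambda\delta}$. After the
first one that contains $A$, no new part meets $A$.
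\end{proof}

\subparagraph*{Partitions on all scales}
Put $D_j=64t\,2^j$, and choose $J$ with $2^J\ge\diam P$. Let $\parts_J=\{P\}$.
For $j=J-1,\ldots,0$, obtain $\parts_j$ by applying Lemma~\ref{lem:split} with
$D=D_j$ to each part of $\parts_{j+1}$, \emph{independently for different
parts}. The parts of $\parts_0$ are singletons. We set $\gamma=6\Delta/t$.

\begin{lemma}\label{lem:branch}
For $1\le j\le J$ and $A\in\balls_j$, the number $M$ of parts of $\parts_{j-1}$
meeting $A$ satisfies, for all $i\ge2$,
\[\E\binom Mi\le w_j(A)\,e^\gamma(e^\gamma-1)^{i-1}.\]
\end{lemma}
\begin{proof}
The generating function $g_s(z)=e^{-s}z/(1-(1-e^{-s})z)$ of $\Geo(s)$ satisfies
$1-1/g_s(z)=e^s(1-1/z)$. Therefore $g_s\circ g_{s'}=g_{s+s'}$. In other words,
a sum of $\Geo(s)$ many independent copies of $\Geo(s')$ is distributed as
$\Geo(s+s')$.

Let $w=w_j(A)$, and let $M_l$ count the parts of $\parts_l$ meeting $A$. For
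$l\ge j-1$ we have $\diam A=w2^{j+2}\le D_l/8$. Condition on $\parts_{l+1}$ and
apply Lemma~\ref{lem:split} to the non-empty sets $A\cap C$,
$C\in\parts_{l+1}$. It shows that $M_l$ is a sum of $M_{l+1}$ independent
variables, each dominated by $\Geo(s_l)$ with $s_l=24\Delta w2^{j+2}/D_l$. As
$M_J=1$ and $\sum_{l\ge j-1}s_l\le\gamma w$, downward induction gives
$M\preceq\Geo(\gamma w)$.

The $i$-th binomial moment of $\Geo(s)$ is the coefficient of $x^i$ in
$g_s(1+x)$, which is $e^s(e^s-1)^{i-1}$. Finally,
$e^{\gamma w}-1\le w(e^\gamma-1)$ by convexity.
\end{proof}

\section{Approximation scheme}
\label{sec:scheme}

Given $c\ge17$, we use the hierarchy above with $t=c^2/264$, so that
$\gamma=1584\Delta/c^2$. Fix a total order on $P$, and let $\pi_j:P\to P$ send
each point to the least element of its part in $\parts_j$. Since the partitions
are nested,
\begin{equation}\label{eq:pi}
\pi_0=\mathrm{id},\qquad \pi_i\circ\pi_l=\pi_{\max(i,l)}.
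\end{equation}
For $A\subseteq P$ and $1\le i\le J$, put
\[\sigma_i(A)=\pi_{i-1}(A)\cup\pi_i(A).\]
For $0\le j\le J$, the approximation complex $X_j$ consists of the vertices $P$
and all faces of the simplices $\sigma_i(A)$ with $1\le i\le j$ and
$A\in\balls_i$. Clearly $X_j\subseteq X_{j+1}$.

\subparagraph*{Interleaving}
We compare $X_j$ with a larger complex that is never computed. Let $Y_j$
consist of the non-empty $\sigma\subseteq P$ such that
$\pi_j(\sigma)\subseteq\pi_j(A)$ for some $A\in\balls_j$. By (B2) and
\eqref{eq:pi}, we have $Y_j\subseteq Y_{j+1}$ and $X_j\subseteq Y_j$. The
complex $Y_0=X_0$ has no edges.

\begin{lemma}\label{lem:sandwich}
$\ri_{2^j}\subseteq Y_j\subseteq\ri_{132t\,2^j}$.
\end{lemma}
\begin{proof}
The first inclusion follows from (B1). If $\pi_j(\sigma)\subseteq\pi_j(A)$,
each point of $\sigma$ shares a part of $\parts_j$ with a point of $A$. Thus
$\diam\sigma\le2D_j+2^{j+2}\le132t\,2^j$.
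\end{proof}

\begin{lemma}\label{lem:retract}
The inclusion $X_j\subseteq Y_j$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
The map $\pi_j$ is simplicial from $Y_j$ to $X_j$, and we show that it is a
homotopy inverse. As a self-map of $Y_j$, it is contiguous to the identity,
because $\pi_j(\sigma\cup\pi_j(\sigma))=\pi_j(\sigma)$.

For $X_j$, it suffices to show that $\pi_{l-1}$ and $\pi_l$ are contiguous
simplicial self-maps of $X_j$ for $1\le l\le j$. A vertex $p$ lies in some
$A\in\balls_l$, so $\{\pi_{l-1}(p),\pi_l(p)\}\subseteq\sigma_l(A)$. For
$\sigma=\sigma_i(A)$ with $i\le j$ and $A\in\balls_i$, equation~\eqref{eq:pi}
gives
\[
\pi_{l-1}(\sigma)\cup\pi_l(\sigma)=
\begin{cases}\sigma&\text{if }l\le i,\\ \sigma_l(A)&\text{if }l>i.\end{cases}
\]
In the second case, $A$ lies in a member of $\balls_l$ by (B2). So the set is a
simplex of $X_j$ in both cases.
\end{proof}

For $\alpha>0$, let $j(\alpha)$ be the least $j\in\{0,\ldots,J\}$ with
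$2^j\ge\alpha/c$, or $J$ if there is none.

\begin{theorem}\label{thm:ratio}
For every outcome of the random choices, $(X_{j(\alpha)})_{\alpha>0}$ is a
homotopy $c$-approximation of the Rips filtration.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:sandwich}, $Y_J$ is the full simplex and
$\ri_{\alpha/c}\subseteq Y_{j(\alpha)}$. If $j(\alpha)\ge1$, then
$132t\,2^{j(\alpha)}<264t\alpha/c=c\alpha$, so
$Y_{j(\alpha)}\subseteq\ri_{c\alpha}$. If $j(\alpha)=0$, this inclusion is
trivial. Now apply Lemma~\ref{lem:retract}.
\end{proof}

\subparagraph*{Complexity bounds}
Each ball contributes to the expected size in proportion to its weight.

\begin{theorem}\label{thm:size}
For every $k\ge1$, the expected size of the $k$-skeleton of $X_J$ is at most
\begin{equation}\label{eq:size}
2n+96\,n\,e^\gamma\sum_{i=1}^k(3e^\gamma-3)^i=O(n)\,2^{O(k\Delta/c^2)}.
\end{equation}
Given $\Delta$, this skeleton and its filtration can be computed in expected
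time $n^{O(1)}$ times this bound.
\end{theorem}
\begin{proof}
Let $A\in\balls_j$ and $M=|\pi_{j-1}(A)|$. The simplex $\sigma_j(A)$ is the
union of the $M$ sets $\{p,\pi_j(p)\}$ with $p\in\pi_{j-1}(A)$. If $M=1$, it is
a vertex or an edge $\{p,\pi_j(p)\}$ with $p=\pi_{j-1}(p)\ne\pi_j(p)$. A point
$p$ satisfies this condition for at most one $j$. So these edges and all
vertices together number at most $2n$.

If $M\ge2$, a face of dimension at most $k$ is obtained by choosing at most
$k+1$ of the $M$ sets and a non-empty subset of each. Since $3M\le9\binom M2$,
the number of such faces is at most
\[\sum_{i=1}^{k+1}3^i\binom Mi\le2\sum_{i=2}^{k+1}3^i\binom Mi.\]
By Lemma~\ref{lem:branch}, the right side has expectation at most
$6w_j(A)e^\gamma\sum_{i=1}^k(3e^\gamma-3)^i$. Summing with
Lemma~\ref{lem:weight} gives the left side of~\eqref{eq:size}. For
$\gamma\le1/8$ we have $3e^\gamma-3\le2/5$, and the bound is $O(n)$. For
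$\gamma>1/8$ it is $n2^{O(k\gamma)}$.

We count arithmetic operations on reals and random draws at unit cost. The nets
and balls change only at levels $j$ where $2^j$ is within a constant factor of
a distance in $P$. A part is split at the level determined by its diameter, and
there are fewer than $n$ splits, each using $O(n\log n)$ balls in expectation.
If $\balls_j=\balls_{j-1}$ and $\parts_j=\parts_{j-1}$, then $X_j=X_{j-1}$.
So only $O(n^2)$ levels have to be visited, and at these we list the faces
counted above.
\end{proof}

\begin{theorem}[Main theorem]\label{thm:main}
Every $n$-point metric space of doubling dimension at most $\Delta$ has a
homotopy $113\sqrt\Delta$-approximation of its Rips filtration with at most
$75n$ simplices in total. Given $\Delta$, it can be computed in expected
polynomial time. In particular, the factor $113\sqrt{\log_2n}$ is achieved for
every metric space, and the factor $O(\sqrt d)$ in every $d$-dimensional normed
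space.
\end{theorem}
\begin{proof}
For $c=113\sqrt\Delta$ we have $\gamma<1/8$. For every $k$, the
bound~\eqref{eq:size} is then at most $2n+96e^{1/8}\cdot\frac23n<74.6n$. By
Markov's inequality, an expected constant number of trials produces at most
$75n$ simplices. Theorem~\ref{thm:ratio} gives the factor.
\end{proof}

\section{Constant approximation factors}
\label{sec:const}

For constant $c$, Theorem~\ref{thm:size} controls only skeleta of small
dimension. To handle all dimensions, we deform $\ri_r$ into a small subcomplex
of $\ri_{2r}$.

\subparagraph*{Smoothing}
Fix $r>0$ and put $\beta=16\ln n$. Let $\Sigma$ be the simplex of probability
measures on $P$, with points of $P$ regarded as Dirac measures. Define a
symmetric bilinear form $Q$ and a continuous map $T:\Sigma\to\Sigma$ by
\[
Q(\mu,\nu)=\sum_{\dist(x,y)>r}\mu(x)\nu(y),\qquad
T\mu(a)=\frac{e^{-\beta Q(\mu,a)}}{\sum_{a'\in P}e^{-\beta Q(\mu,a')}}.
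\]
We write $\Ent$ for entropy and $\KL$ for relative entropy, with natural
logarithms.

\begin{lemma}\label{lem:drift}
If $\mu\in|\ri_r|$, then $Q(T^i\mu,T^{i+1}\mu)\le1/8$ for all $i\ge0$.
\end{lemma}
\begin{proof}
The function $F(\mu,\nu)=\beta Q(\mu,\nu)-\Ent\mu-\Ent\nu$ is symmetric. Also
$F(\mu,\nu)-F(\mu,T\mu)=\KL(\nu\|T\mu)\ge0$ for all $\mu,\nu\in\Sigma$. Hence
\[F(T^i\mu,T^{i+1}\mu)\le\dots\le F(\mu,T\mu)\le F(\mu,\mu).\]
For $\mu\in|\ri_r|$ we have $Q(\mu,\mu)=0$, so $F(\mu,\mu)\le0$. Entropies are
at most $\ln n$, and thus $\beta Q(T^i\mu,T^{i+1}\mu)\le2\ln n$.
\end{proof}

Let $h=O(\log\beta)$ be the least even integer with
$2^{-h}\ln n\le1/(32\beta^2)$, and put $N=e^{2h\beta^2}$. The next lemma says
that $T^h$ has a small image. Its proof iterates Maurey's empirical
method~\cite{pisier}.

\begin{lemma}\label{lem:packing}
A subset of $T^h(\Sigma)$ with pairwise $\ell_1$-distances greater than
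$1/(2\beta)$ has at most $N$ elements.
\end{lemma}
\begin{proof}
Put $m_i=2^{-i}\ln n$ and $\ell_i=\lceil\beta^2/(2m_i)\rceil$. For a tuple $x$
of points, let $\hat x$ be its empirical measure. We define random measures
$\nu_0,\ldots,\nu_h$. The measure $\nu_0$ is uniform, and $\nu_{i+1}=T\hat x$,
where $x$ consists of $\ell_i$ independent samples from $\nu_i$. We claim that
for any fixed $\mu\in\Sigma$, conditionally on $\nu_i$,
\begin{equation}\label{eq:step}
\KL(\mu\|\nu_i)\le m_i\quad\Longrightarrow\quad
\Pr\bigl[\KL(T\mu\|\nu_{i+1})\le m_{i+1}\bigr]\ge e^{-2\beta^2}.
\end{equation}
Write $\ell=\ell_i$. The definition of $T$ gives
\[
\KL(T\mu\|T\hat x)=\beta\,\E_{a\sim T\mu}Q(\hat x-\mu,a)
+\ln\E_{a\sim T\mu}e^{-\beta Q(\hat x-\mu,a)}.
\]
Suppose first that $x$ is drawn from $\mu^{\otimes\ell}$. The first term has
mean zero. By Jensen's inequality and Hoeffding's lemma, the second has mean at
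most $\beta^2/(8\ell)\le m_i/4$. So the set $G$ of tuples with
$\KL(T\mu\|T\hat x)\le m_i/2$ has $\mu^{\otimes\ell}(G)\ge1/2$. The data
processing inequality for the indicator of $G$ now yields
\[
\ell m_i\ge\KL(\mu^{\otimes\ell}\|\nu_i^{\otimes\ell})
\ge\tfrac12\ln\bigl(1/\nu_i^{\otimes\ell}(G)\bigr)-\ln2.
\]
Since $2\ell m_i+\ln4\le\beta^2+2\ln n+\ln4\le2\beta^2$, this
proves~\eqref{eq:step}.

Every $\mu$ satisfies $\KL(\mu\|\nu_0)\le m_0$. Applying~\eqref{eq:step} $h$
times, we get $\KL(T^h\mu\|\nu_h)\le m_h$ with probability at least $1/N$.
In that event, Pinsker's inequality gives
$\|T^h\mu-\nu_h\|_1\le\sqrt{2m_h}\le1/(4\beta)$. The process $(\nu_i)$ does not
depend on $\mu$, and these events are disjoint for distinct points of the
given subset.
\end{proof}

\subparagraph*{Rounding}
We now turn the small image into a small complex.

\begin{proposition}\label{prop:compress}
The inclusion $|\ri_r|\hookrightarrow|\ri_{2r}|$ is homotopic to a map into a
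subcomplex $K\subseteq\ri_{2r}$ with at most $(4N)^{16}$ simplices.
\end{proposition}
\begin{proof}
For $\mu\in\Sigma$, let $A(\mu)=\{a\in P:Q(\mu,a)<1/2\}$. The closed $r$-balls
around two points of $A(\mu)$ both have mass greater than $1/2$, so they
intersect. Thus $\diam A(\mu)\le2r$. On $U=\{\mu:A(\mu)\ne\emptyset\}$, define
a continuous map $g:U\to|\ri_{2r}|$ by normalizing the weights
$\max(0,1/2-Q(\mu,a))$. The support of $g(\mu)$ is $A(\mu)$.

Let $\mu\in|\ri_r|$. Its support lies in $A(\mu)$, so the inclusion is linearly
homotopic to $g$ on $|\ri_r|$. By Lemma~\ref{lem:drift}, the average of
$Q(T^i\mu,a)+Q(T^{i+2}\mu,a)$ over $a\sim T^{i+1}\mu$ is at most $1/4$. Some $a$
attains this bound, so the segment from $T^i\mu$ to $T^{i+2}\mu$ lies in $U$.
As $h$ is even, the inclusion is homotopic to $g\circ T^h$.

Let $Z=T^h(|\ri_r|)$, and let $Z_0\subseteq Z$ be maximal with pairwise
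$\ell_1$-distances greater than $1/(2\beta)$. Then $|Z_0|\le N$ by
Lemma~\ref{lem:packing}. Choose independent uniform numbers $\xi_a\in[0,1]$ for
$a\in P$, and put $\tau=2\ln(4N)$. For $z\in Z_0$, define
\[
S^-(z)=\{a: Q(z,a)\le\tfrac14,\ \xi_a\le\tau\,Tz(a)\},\qquad
S^+(z)=\{a:\xi_a\le e^2\tau\,Tz(a)\}.
\]
By Lemma~\ref{lem:drift}, the points with $Q(z,a)\le1/4$ have $Tz$-mass at
least $1/2$. So $S^-(z)$ is empty with probability at most
$e^{-\tau/2}=1/(4N)$. Moreover, $\E\,2^{|S^+(z)|}\le e^{e^2\tau}\le(4N)^{15}$.
By a union bound and Markov's inequality, we can fix $\xi$ such that each
$S^-(z)$ contains a point $a_z$ and $\sum_z2^{|S^+(z)|}\le(4N)^{16}$. Let $K$
consist of the simplices of $\ri_{2r}$ that lie in some $S^+(z)$.

Take a partition of unity $(\varphi_z)$ on $Z$ subordinate to the open
$\ell_1$-balls of radius $1/\beta$ around $Z_0$, and put
$f(\mu)=\sum_z\varphi_z(\mu)a_z$. Note that
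$|Q(\mu-\mu',a)|\le\|\mu-\mu'\|_1/2$ for $\mu,\mu'\in\Sigma$. If
$\varphi_z(\mu)>0$, then $Q(\mu,a_z)\le1/4+1/(2\beta)<1/2$. So $f(\mu)$ is
supported in $A(\mu)$, and $f$ is linearly homotopic to $g$ on $Z$. If also
$\varphi_{z'}(\mu)>0$, then $\|z-z'\|_1<2/\beta$. This gives $Tz'\le e^2\,Tz$
pointwise, and hence $a_{z'}\in S^+(z)$. So $f$ takes values in $|K|$, and
$f\circ T^h$ is the required map.
\end{proof}

\begin{theorem}\label{thm:quasi}
Over any field, the Rips filtration of every $n$-point metric space has a
$\sqrt2$-approximation of size $n^{O(\log n\log\log n)}$.
\end{theorem}
\begin{proof}
A bar $[r,b)$ of degree $k\ge1$ with $b>2r$ contributes to the rank of
$H_k(\ri_r)\to H_k(\ri_{2r})$. By Proposition~\ref{prop:compress}, at most
$(4N)^{16}$ such bars are born at $r$. Each forces a $k$-simplex in $K$, so
$2^{k+1}-1\le(4N)^{16}$. There are fewer than $n^2$ birth values $r$, and
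$\ln N=O(\log^2n\log\log n)$. Apply Lemma~\ref{lem:realize}.
\end{proof}

\subparagraph*{Euclidean point sets}
In Euclidean space, a grid can replace Proposition~\ref{prop:compress}. Grids
serve related purposes in~\cite{ckr-digital,ekk}. The point here is that the
number of cubes is only singly exponential in the dimension.

\begin{theorem}\label{thm:euclid}
Let $0<\eps\le1/2$. For $n$ points in a Euclidean space of any dimension, the
\v Cech filtration has a $(1+\eps)$-approximation and the Rips filtration has a
$(2^{1/4}+\eps)$-approximation, both of size $n^{O(\eps^{-2}\log(1/\eps))}$.
\end{theorem}
\begin{proof}
There is a linear map to $\R^m$, with $m=O(\eps^{-2}\log n)$, that changes the
radius of the smallest enclosing ball of every subset of $P$ by a factor of at
most $1+\eps$~\cite{kr,sheehy-proj}. At the cost of this factor, we assume
$P\subset\R^m$.

For $r>0$, take a grid of side $\eps r/\sqrt m$. The closed cubes that meet an
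$r$-ball around $P$ cover these balls, and they lie in the union of the
$(1+\eps)r$-balls. The unit ball has volume at most $(2\pi e/m)^{m/2}$, and a
cube has $3^m$ faces. So these cubes form a complex with $n(1/\eps)^{O(m)}$
cells. By the nerve theorem, which is compatible with inclusions,
$H(\cech_r)\to H(\cech_{(1+\eps)r})$ has total rank at most
$n(1/\eps)^{O(m)}$ and vanishes above degree $m$.

A bar $[a,b)$ of positive degree with $b>(1+\eps)^2a$ contains $[r,(1+\eps)r]$,
where $r$ is the least integer power of $1+\eps$ with $r\ge a$. Since
$a\in[\delta/2,\delta]$ for some distance $\delta$ in $P$, only $O(n^2/\eps)$
values of $r$ occur. Lemma~\ref{lem:realize} gives a $(1+\eps)$-approximation
of size $n^3(1/\eps)^{O(m)}$. Finally, $\alpha\mapsto\cech_{2^{-3/4}\alpha}$ is
a $2^{1/4}$-approximation of the Rips filtration. Dividing $\eps$ by a constant
gives both claims.
\end{proof}

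\section{Lower bounds for approximation schemes}
\label{sec:lower}

Each bound in this section uses Lemma~\ref{lem:factor} to show that a single
complex $X_{c\alpha}$ is large. The bounds therefore also apply to complexes
connected by arbitrary simplicial maps, as in~\cite{ckr}. In
Theorems~\ref{thm:proj} and~\ref{thm:hyp} it is enough to use at most $n$
points, since we can add points far away from all others.

\subparagraph*{Graphs of large girth}
We first show that Theorem~\ref{thm:size} has the right exponent for fixed $k$,
following the idea of~\cite{mccabe}.

\begin{theorem}\label{thm:girth}
Let $c\ge1$, let $\Delta\ge2$ be an integer, and let $n\ge2^{\Delta-1}$. Put
$q=\lfloor2^{(\Delta-2)/(3c^2)}\rfloor$. There is an $n$-point metric space of
doubling dimension at most $\Delta$ for which every $c$-approximation has at
least $n(q-4)/8$ edges. Hence size $O(n)$ requires $c=\Omega(\sqrt\Delta)$, and
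$c=\Omega(\sqrt{\log n})$ for general metric spaces.
\end{theorem}
\begin{proof}
Assume $q>4$. Put $g=3\lfloor c^2\rfloor$ and $m=2^{\Delta-1}\ge2q^g$. Let $G$
be an edge-maximal graph on $m$ vertices with degrees at most $q$ and no cycle
of length at most $g$. Any two vertices of degree less than $q$ are at distance
less than $g$, so there are at most $q^g\le m/2$ of them. Thus $G$ has at least
$mq/4$ edges, and $\dim H_1(G)\ge m(q-4)/4$.

Give the vertex set $V$ the metric $\min(g,\dist_G)$. Then $\ri_1(V)=G$. Send
each edge of $\ri_{c^2}(V)$ to the unique shortest path in $G$ between its ends.
The boundary of a triangle goes to a closed walk of length at most $g$, which
is zero as a chain. This defines a left inverse of
$H_1(\ri_1(V))\to H_1(\ri_{c^2}(V))$.

Give $g\Z\times V$ the maximum metric. Any subset splits into $m$ subsets of
lines, so the doubling dimension is at most $\log_2(2m)=\Delta$. Take $n$
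points that include $\lfloor n/m\rfloor\ge n/(2m)$ full copies of $V$. Since
$g>c^2$, no edge joins different copies at scale $c^2$, and the ranks add up.
\end{proof}

\subparagraph*{Long bars in high degree}
Next, we cover a sphere by few open sets such that no short chain of them joins
antipodal points. Fix integers $b\ge2$ and $h\ge3$, and put $d=b^h$ and
$\eps=1/(4h)$. Index the coordinates of $\R^d$ by the leaves of the complete
$b$-ary tree of depth $h$. For a node $u$, let $\|z\|_u$ be the maximum of
$|z(e)|$ over the leaves $e$ in the subtree of $u$. Let
$S=\{z\in\R^d:\|z\|_\infty=1\}$.

A \emph{selector} $s$ picks a child $s(u)$ of each inner node $u$. It
\emph{sees} the leaves in the subtrees of the picked nodes. A \emph{type}
$\tau=(s,y)$ consists of a selector and a value $y(e)\in\eps\Z\cap[-1,1]$ for
each seen leaf $e$. We put $-\tau=(s,-y)$ and
\[
U_\tau=\{z\in S:\ \|z\|_{s(u)}>\|z\|_u-\eps\text{ for inner }u,\ \
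|z(e)-y(e)|<\eps\text{ for seen }e\}.
\]
These open sets cover $S$: pick children of largest norm, and round the seen
coordinates. Also $U_{-\tau}=-U_\tau$. There are at most $2d/b$ inner nodes,
and the picks at each depth reveal $d/b$ leaves. So the logarithm of the number
of types is at most
\begin{equation}\label{eq:types}
b^{h-1}\bigl(2\ln b+h\ln(8h+1)\bigr).
\end{equation}

\begin{lemma}\label{lem:chain}
If $z_0,\ldots,z_h\in S$ and each pair $z_{i-1},z_i$ lies in a common set
$U_{\tau_i}$, then $z_h\ne-z_0$.
\end{lemma}
\begin{proof}
Let $u_0$ be the root, and let $u_i$ be the child of $u_{i-1}$ picked by
$\tau_i$. On all leaves in the subtree of $u_i$, the vectors $z_{i-1}$ and
$z_i$ differ by less than $2\eps$. Therefore
\[\|z_i\|_{u_i}>\|z_{i-1}\|_{u_i}-2\eps>\|z_{i-1}\|_{u_{i-1}}-3\eps.\]
At the leaf $e=u_h$, we get $|z_h(e)|>1-3h\eps=1/4$ and
$|z_h(e)-z_0(e)|<2h\eps=1/2$. So $z_h(e)\ne-z_0(e)$.
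\end{proof}

Let $\tilde P$ be the set of types with $U_\tau\ne\emptyset$, with the path
metric of the intersection graph of the sets $U_\tau$. This graph is connected
because $S$ is. Let $P=\tilde P/\pm$, with the quotient metric.

\begin{lemma}\label{lem:rp}
If $h=3r$ for an integer $r$, then $H_{d-1}(\ri_1(P))\to H_{d-1}(\ri_r(P))$ is
non-zero over $\mathbb F_2$.
\end{lemma}
\begin{proof}
First, $\dist(\tau,-\tau)>h$ for all $\tau\in\tilde P$. Otherwise, allowing
repetitions, there are types $\tau=\tau_0,\ldots,\tau_h=-\tau$ and points
$z_i\in U_{\tau_i}\cap U_{\tau_{i+1}}$ for $0\le i<h$. Setting
$z_h=-z_0\in U_{\tau_h}$ contradicts Lemma~\ref{lem:chain}.

Given a simplex of $\ri_r(P)$ and a lift of one vertex, each other vertex thus
has a unique lift within distance $r$ of it. Two such lifts $\tau,\tau'$ satisfy
$\dist(\tau,-\tau')>h-2r=r$, and hence $\dist(\tau,\tau')\le r$. So each simplex
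has exactly two lifts, they are disjoint, and
$|\ri_r(\tilde P)|\to|\ri_r(P)|$ is a double cover. Let
$w\in H^1(\ri_r(P);\mathbb F_2)$ be its class.

Normalizing the weights $\dist(z,S\setminus U_\tau)$ defines a map
$S\to|\ri_1(\tilde P)|$ that commutes with the involutions. It descends to a
map $\R P^{d-1}\to|\ri_1(P)|\subseteq|\ri_r(P)|$, along which the double cover
pulls back to $S\to\R P^{d-1}$. Hence $w$ pulls back to the generator of
$H^1(\R P^{d-1};\mathbb F_2)$, and $w^{d-1}$ is non-zero on the image of the
fundamental class.
\end{proof}

\begin{theorem}\label{thm:proj}
For every fixed $c\ge1$ and all large $n$, there is an $n$-point metric space
for which every $c$-approximation over $\mathbb F_2$ has at least
$n^{(\ln n)^{1/(3c^2)}}$ simplices.
\end{theorem}
\begin{proof}
Take $r=\lfloor c^2\rfloor$, $h=3r$ and $b=\lceil(2\ln n)^{(h+1)/h^2}\rceil$.
Then~\eqref{eq:types} is $O((\ln n)^{1-1/h^2}\ln\ln n)$, so $|P|\le n$ for large
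$n$. Distances are integers, so $\ri_{c^2}=\ri_r$. By Lemmas~\ref{lem:factor}
and~\ref{lem:rp}, the complex $X_c$ has a $(d-1)$-simplex, and therefore at
least $2^d-1$ simplices. The claim follows from $d\ge(2\ln n)^{1+1/h}$ and
$h\le3c^2$.
\end{proof}

\subparagraph*{Products of hyperbolic manifolds}
For growing $c$, we use a space with no small simplicial model. Fix a closed
connected hyperbolic $3$-manifold $\man$. For points $x_i\in\Hyp^3$ and weights
$\lambda_i\ge0$ with sum $1$, define the \emph{barycenter} as the minimizer of
$y\mapsto\sum_i\lambda_i\ln\cosh\dist(y,x_i)$. The appendix proves the following
variant of the estimates in~\cite{bcg,ls}.

\begin{lemma}\label{lem:bary}
The barycenter exists, is unique, commutes with isometries, and lies in every
closed ball containing the $x_i$. With $\lambda_i=a_i^2$, it is a smooth
function of the point $a$ on the unit sphere, and its differential $L$
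satisfies $\sqrt{\det LL^{\mathsf T}}\le16$.
\end{lemma}

\begin{lemma}\label{lem:dominate}
There is a constant $C$ such that, if the identity of $\man^k$ factors up to
homotopy through a finite simplicial complex $K$, then $K$ has at least
$(k/C)^{3k/2}$ simplices.
\end{lemma}
\begin{proof}
Let $d=3k$, and let $f:\man^k\to|K|$ and $g:|K|\to\man^k$ satisfy
$gf\simeq\mathrm{id}$. By cellular approximation, we may assume that $f$ maps
into the $d$-skeleton. On each simplex, lift $g$ to $(\Hyp^3)^k$, take
barycenters of the lifted vertices in each factor, and project back. The result
does not depend on the lift and is consistent on common faces. It defines a map
$g'$, which is homotopic to $g$ along geodesics between the lifts. Thus $g'f$
has odd degree and is surjective.

Parametrize a $d$-simplex by the non-negative orthant of the unit sphere $S^d$.
The determinant of a positive semidefinite matrix is at most the product of the
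determinants of its diagonal blocks. So by Lemma~\ref{lem:bary}, the Jacobian of
$g'$ is at most $16^k$ in absolute value, and the image of the simplex has
volume at most $16^k\vol(S^d)$. Images of lower-dimensional simplices have
volume zero. The claim follows from $\vol(\man^k)=\vol(\man)^k$ and
$\vol(S^d)=(O(1/d))^{d/2}$.
\end{proof}

\begin{theorem}\label{thm:hyp}
There is a constant $\kappa>0$ such that, for all large $n$ and all
$1\le c\le\ln n$, some $n$-point metric space has no homotopy $c$-approximation
of size less than $n^{\kappa\ln\ln n/\ln(2c)}$. Hence, for a constant $A\ge1$,
size $n^A$ requires $c\ge(\ln n)^{\Omega(1/A)}$.
\end{theorem}
\begin{proof}
Let $r_0$ be a quarter of the injectivity radius of $\man$, and put
$\eps=r_0/(2c^2)$. Choose $W\subset\man$ such that the open $\eps$-balls around
$W$ cover $\man$ and $|W|\le C_0c^6$, where $C_0\ge2$ is a constant. Let
$k=\lfloor\ln n/\ln(C_0c^6)\rfloor$, and let $P=W^k$ with the maximum metric.
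Then $|P|\le n$.

A partition of unity subordinate to the open $\eps$-balls around $P$ gives a
map $f:\man^k\to|\ri_{2\eps}(P)|$. A subset of $\man$ of diameter at most $r_0$
lifts isometrically to $\Hyp^3$, uniquely up to deck transformations. So
barycenters in each factor define a map $g:|\ri_{r_0}(P)|\to\man^k$. By
Lemma~\ref{lem:bary}, the composite $gf$ moves each coordinate by at most
$\eps$, and it is therefore homotopic to the identity.

Since $r_0=c^2\cdot2\eps$, Lemma~\ref{lem:factor} shows that the identity of
$\man^k$ factors up to homotopy through one complex of the approximation. By
Lemma~\ref{lem:dominate}, this complex has $e^{\Omega(k\ln k)}$ simplices. For
$c\le\ln n$, we have $k=\Omega(\ln n/\ln(2c))$ and $\ln k=\Omega(\ln\ln n)$.
\end{proof}

\section{Conclusion}
\label{sec:concl}

The best factor for approximations of linear size is $\Theta(\sqrt{\log n})$
for general metric spaces, and $\Theta(\sqrt\Delta)$ in doubling dimension
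$\Delta$. For a fixed factor $c$, the worst-case size is exponential if
$c<\sqrt2$ by~\cite{mccabe}. If $c\ge\sqrt2$, it is at most quasi-polynomial,
and over $\mathbb F_2$ it is not polynomial.

We have not determined the best factor for polynomial size. For homotopy
approximations of size $n^A$ with $A>1$, it lies between
$(\log n)^{\Omega(1/A)}$ and $O(\sqrt{\log n})$. We also do not know whether
Theorem~\ref{thm:quasi} holds for homotopy approximations, because
Proposition~\ref{prop:compress} treats each scale separately.

Finally, Theorems~\ref{thm:proj} and~\ref{thm:hyp} count simplices, and they do
not produce superpolynomially many long bars. It remains possible that general
cell complexes achieve a constant factor with polynomial size.

\begin{thebibliography}{99}

\bibitem{aak} K.~Adiprasito, S.~Avvakumov and R.~Karasev.
A subexponential size triangulation of $\R P^n$. arXiv:2009.02703.

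\bibitem{bartal} Y.~Bartal.
Probabilistic approximation of metric spaces and its algorithmic applications.
In \emph{Proc.\ FOCS}, 1996.

\bibitem{bcg} G.~Besson, G.~Courtois and S.~Gallot.
Entropies et rigidit\'es des espaces localement sym\'etriques de courbure
strictement n\'egative. \emph{Geom.\ Funct.\ Anal.}~5, 1995.

\bibitem{bl} A.~Blumberg and M.~Lesnick.
Universality of the homotopy interleaving distance.
\emph{Trans.\ Amer.\ Math.\ Soc.}~376, 2023.

\bibitem{ckr} A.~Choudhary, M.~Kerber and S.~Raghvendra.
Polynomial-sized topological approximations using the permutahedron.
arXiv:1601.02732.

\bibitem{ckr-digital} A.~Choudhary, M.~Kerber and S.~Raghvendra.
Improved topological approximations by digitization.
In \emph{Proc.\ SODA}, 2019.

\bibitem{ckr-cubical} A.~Choudhary, M.~Kerber and S.~Raghvendra.
Improved approximate Rips filtrations with shifted integer lattices and cubical
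complexes. arXiv:2105.05151.

\bibitem{eh} H.~Edelsbrunner and J.~Harer.
\emph{Computational Topology: An Introduction}. AMS, 2010.

\bibitem{ekk} H.~Edelsbrunner, M.~Kahle and S.~Kanazawa.
Maximum persistent Betti numbers of \v Cech complexes. arXiv:2409.05241.

\bibitem{frick} F.~Frick, K.~Hosseini, E.~Myzelev, A.~Narnapatti and
A.~Vasileuski. A topological Figiel--Lindenstrauss--Milman theorem and its
applications. arXiv:2609.10402.

\bibitem{gkl} A.~Gupta, R.~Krauthgamer and J.~R.~Lee.
Bounded geometries, fractals, and low-distortion embeddings.
In \emph{Proc.\ FOCS}, 2003.

\bibitem{hatcher} A.~Hatcher.
\emph{Algebraic Topology}. Cambridge University Press, 2002.

\bibitem{kr} M.~Kerber and S.~Raghvendra.
Approximation and streaming algorithms for projective clustering via random
projections. In \emph{Proc.\ CCCG}, 2015.

\bibitem{ls} J.-F.~Lafont and B.~Schmidt.
Simplicial volume of closed locally symmetric spaces of non-compact type.
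\emph{Acta Math.}~197, 2006.

\bibitem{mccabe} K.~McCabe.
Lower bounds for approximating the Vietoris-Rips filtration. arXiv:2607.06524.

\bibitem{mpvx} G.~L.~Miller, R.~Peng, A.~Vladu and S.~C.~Xu.
Improved parallel algorithms for spanners and hopsets.
In \emph{Proc.\ SPAA}, 2015.

\bibitem{pisier} G.~Pisier.
Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--1981.

\bibitem{sheehy} D.~Sheehy.
Linear-size approximations to the Vietoris-Rips filtration. arXiv:1203.6786.

\bibitem{sheehy-proj} D.~Sheehy.
The persistent homology of distance functions under random projection.
In \emph{Proc.\ SoCG}, 2014.

\end{thebibliography}

\appendix
\section{Missing proofs}

\subparagraph*{Proof of Lemma~\ref{lem:bary}}
The function $\phi_i(y)=\cosh\dist(y,x_i)$ is smooth on $\Hyp^3$ and has Hessian
$\phi_iI$. So $u_i=\nabla\ln\phi_i$ has length $\tanh\dist(y,x_i)<1$, and the
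Hessian of $\sum_i\lambda_i\ln\phi_i$ is
\[I-\Gamma,\qquad\text{where }\Gamma=\sum_i\lambda_iu_iu_i^{\mathsf T}.\]
The matrix $\Gamma$ is positive semidefinite with trace less than $1$, so the
Hessian is positive definite. The function is also proper, and hence it has a
unique minimizer, which commutes with isometries. Projecting onto a closed ball
that contains the $x_i$ does not increase the distance to any of them, so the
minimizer lies in that ball.

The minimizer is characterized by $\sum_ia_i^2u_i(y)=0$, and it is smooth in $a$
by the implicit function theorem. Let $V$ be the matrix with columns $a_iu_i$,
so that $VV^{\mathsf T}=\Gamma$. Differentiating shows that $L$ is the
restriction of $-2(I-\Gamma)^{-1}V$ to the tangent space of the sphere.
Therefore
\[\sqrt{\det LL^{\mathsf T}}\le\frac{8\sqrt{\det\Gamma}}{\det(I-\Gamma)}.\]
Let $\eta_1\ge\eta_2\ge\eta_3\ge0$ be the eigenvalues of $\Gamma$. Their sum is
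less than $1$, so $\eta_2,\eta_3\le1/2$ and
\[1-\eta_1>\eta_2+\eta_3\ge2\sqrt{\eta_2\eta_3}\ge2\sqrt{\det\Gamma}.\]
Hence $\det(I-\Gamma)\ge\frac12\sqrt{\det\Gamma}$, which gives the bound $16$.
\qed

\end{document}
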